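\documentclass[12pt]{article}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\M}{\mathbf M}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

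\begin{center}
\LARGE\textbf{Finitely-Presented Supersingular\\ Representations of $GL_3(\Qp)$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\large\textbf{Abstract}\end{center}

We prove that the irreducible mod $p$ representations of $GL_3(\Qp)$ of canonical dimension three which occur in Hecke eigenspaces for a definite unitary group are finitely-presented. We also prove that every such eigenspace has a supersingular subquotient which is finitely-presented but not of type $FP_2$. We deduce that, for every prime $p$, the finitely-presented smooth mod $p$ representations of $GL_3(\Qp)$ do not form an abelian category. This disproves the local coherence conjecture of Emerton, Gee and Hellmann.

\section*{Introduction}

A smooth representation of a $p$-adic Lie group is finitely-presented if it is the cokernel of a map between compact inductions of finite-dimensional representations of compact open subgroups. It is of type $FP_2$ if such a presentation can be continued for one more step. Shotton \cite{Sho} showed that the finitely-presented smooth mod $p$ representations form an abelian category whenever the augmented Iwasawa algebra of the group is coherent. For $GL_n(F)$, with $F$ a finite extension of $\Qp$, Timmins \cite{Tim} proved that this algebra is coherent exactly when $n\leq2$. His examples for $n\geq3$ do not give smooth representations, and he left open whether the smooth category is nevertheless abelian. Emerton, Gee and Hellmann conjectured that it is, in Conjecture 6.1.4 of \cite{EGH}.

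A closely related problem is to decide which irreducible representations are finitely-presented. The supersingular representations of $GL_2(\Qp)$ are, by Breuil's classification \cite{Bre}. Schraen \cite{Sch} and Wu \cite{Wu} proved that those of $GL_2(F)$ never are when $F\neq\Qp$. For $n\geq3$, many universal supersingular modules of $GL_n$ are known to be non-admissible \cite{FLLMR}. These results might suggest that finite presentation is special to $GL_2(\Qp)$.

In this article we show that $GL_3(\Qp)$ lies strictly between the two cases of rank one. Its supersingular representations of dimension three which arise from automorphic forms are finitely-presented, but finiteness can fail at the next step. The failure disproves the conjecture. We do not treat $F\neq\Qp$, or supersingular representations which are unrelated to an infinitesimal character.

The proof is geometric. We glue the characteristic varieties of a representation, one for each vertex of the building, into a single space. After a negligible part is removed, what remains is a union of projective surfaces with a negative line bundle. New generators, relations and syzygies are measured by $H^0$, $H^1$ and $H^2$ of its powers, and only $H^2$ survives.

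Several ingredients are due to others. Equations for the characteristic variety were found for $GL_2$ by Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS}. Sorgdrager \cite{Sor} derived them from Casimir elements, and suggested extensions to $GL_3$ and to families. Proposition \ref{casimir} is his argument, carried out in families and for three filtrations at once. Infinitesimal characters in families come from \cite{DPS} and \cite{PQ}. We also use the weight argument of Teleman \cite{Tel} and Halpern-Leistner \cite{HL}, semistable reduction in the manner of Langton \cite{Lan}, and the use of depth in Grothendieck's Lefschetz theory \cite{SGA}.

\section{Main results}

Let $p$ be any prime, $G=GL_3(\Qp)$ and $K=GL_3(\Zp)$.

\begin{thm}\label{A}
The category of finitely-presented smooth representations of $GL_3(\Qp)$ over a perfect field of characteristic $p$ is not abelian.
\end{thm}

From now on $k$ is a finite field of characteristic $p$. If $\pi$ is an admissible representation of $G$ over $k$, its dual $\pi^\vee$ is a finitely-generated module over the Iwasawa algebra $kK$. The \emph{dimension} of $\pi$ is the canonical, or Gelfand--Kirillov, dimension of this module. We call $\pi$ Cohen--Macaulay if this module is.

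Consider a unitary group in three variables over $\mathbb Q$, compact at infinity and split at $p$. Its mod $p$ automorphic forms of a fixed sufficiently small tame level, and arbitrary level at $p$, form an admissible representation of $G$. By a \emph{Hecke eigenspace} we mean a non-zero simultaneous eigenspace in it for the Hecke operators at the good split primes. We deduce Theorem \ref{A} from the following.

\begin{thm}\label{B}
Let $\pi$ be a Hecke eigenspace.
\begin{enumerate}
\item Every irreducible subquotient of $\pi$ of dimension three is finitely-presented.
\item After a finite extension of $k$, $\pi$ has an absolutely irreducible supersingular subquotient of dimension three which is not of type $FP_2$.
\end{enumerate}
\end{thm}

In particular, if $\pi_0$ is as in the first part, then $\Ext^1_G(\pi_0,\pi')$ is finite-dimensional for every admissible $\pi'$. Theorem \ref{B} in turn follows from two local theorems. The first needs a definition.

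\begin{dfn}\label{family}
Let $(\T,\mathfrak n)$ be a complete Noetherian local $W(k)$-algebra with residue field $k$. A \emph{family} is a finitely-generated $\T[[K]]$-module $\M$ without $p$-torsion, with a compatible $\T$-linear action of $G$. Its \emph{special fibre} is $(\M/\mathfrak n\M)^\vee$. The family \emph{has an infinitesimal character} if, for each $\Omega$ in the centre of $U(\mathfrak{gl}_3)$, there is $\chi(\Omega)\in\T^{\rm rig}$ such that $\Omega-\chi(\Omega)$ kills
\[ \big(\T^{\rm rig}\,\widehat\otimes_{\Qp}\,D(K)\big)\otimes_{\T[[K]]}\M. \]
Here $\T^{\rm rig}$ is the ring of functions on the rigid generic fibre, and $D(K)$ is the locally analytic distribution algebra.
\end{dfn}

For example, the reduction of an admissible unitary Banach representation with an infinitesimal character is such a special fibre.

\begin{thm}\label{C}
Let $\pi$ be a subquotient of the special fibre of a family with an infinitesimal character. Then $\pi$ has dimension at most three. If it has dimension three, and is irreducible or Cohen--Macaulay, then it is finitely-presented.
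\end{thm}

Fix a torsion-free cocompact lattice $\Gamma\leq SL_3(\Qp)$, which exists by \cite{BH}.

\begin{thm}\label{D}
Let $\Pi\neq0$ be an admissible representation of $G$ which is injective as a smooth representation of $K$. Let $(\T,\mathfrak n)$ be a commutative local $k$-algebra with residue field $k$, acting on $\Pi$ by $G$-endomorphisms. Then $H_2(\Gamma,\Pi[\mathfrak n])$ is infinite-dimensional.
\end{thm}

Sections \ref{rees} and \ref{geometry} set up the geometry. Theorem \ref{C} is proved in Section \ref{fp}, and Theorem \ref{D} in Section \ref{homology}. In Section \ref{global} we deduce Theorems \ref{B} and \ref{A}, and give an application to patched representations.

\section{Rees algebras over the building}\label{rees}

\subsection{Definitions}

Let $X$ be the Bruhat--Tits building of $G$. We identify a facet with its set of vertices. Vertices have types $0,1,2$, which are preserved by $G^0=\{g\mid\det g\in\Zp^\times\}$ and permuted cyclically by $G$. Let $\e_0,\e_1,\e_2$ be the standard basis of $\Z^3$, and let $\one$ be its sum. If $\n\in\Z^3$ and $x$ has type $l$, we write $n_x=n_l$.

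Let $\mathfrak A_x\subseteq M_3(\Qp)$ be the maximal order of the vertex $x$. For a facet $\sigma$, put
\[ \mathfrak A_\sigma=\bigcap_{x\in\sigma}\mathfrak A_x,\qquad J_\sigma=1+p^2\mathfrak A_\sigma,\qquad \Lambda_\sigma=kJ_\sigma. \]
Let $\m_x$ be the maximal ideal of $\Lambda_x$, and $v_x$ the $\m_x$-adic valuation. The group $J_x$ is uniform, so $\gr\Lambda_x$ is a commutative polynomial ring in nine variables.

In an apartment containing $\sigma$, the order $\mathfrak A_\sigma$ has a basis $p^{c_{ij}}E_{ij}$. Every element of $\Lambda_\sigma$ is a unique ordered power series in the elements $y_{ij}=\exp(p^{2+c_{ij}}E_{ij})-1$. For $x\in\sigma$, each $y_{ij}$ is the corresponding generator of $\Lambda_x$ or its $p$th power. Hence $v_x$ of a power series is the least value of $v_x$ on its monomials. For a chamber, the triple of valuations of each $y_{ii}$ is $\one$. The other six generators form three pairs $\{y_{ij},y_{ji}\}$, with valuations
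\begin{equation}\label{pairs}
\one+(p-1)\e_l\quad\text{and}\quad p\one-(p-1)\e_l\qquad(l=0,1,2).
\end{equation}
We refer to these as the $l$th pair.

Let $t_0,t_1,t_2$ be central variables and $t=t_0t_1t_2$. The Rees algebra of $\sigma$ is the $\Z^3$-graded ring
\[ R_\sigma=\bigoplus_{\n\in\Z^3}\{a\in\Lambda_\sigma\mid v_x(a)\geq n_x\text{ for all }x\in\sigma\}\,t_0^{-n_0}t_1^{-n_1}t_2^{-n_2}. \]
Thus $t_l$ has degree $-\e_l$, and is invertible if $\sigma$ has no vertex of type $l$. For a chamber $C$, the description by monomials gives
\[ R_C/t=k[y_{ij},t_0,t_1,t_2]/(t_0t_1t_2), \]
a commutative ring. Each graded piece of $R_C$ is complete for the $t$-adic filtration, and $t_0,t_1,t_2$ is a central regular sequence with polynomial quotient. So $R_C$ is graded Noetherian, and finitely-generated graded modules have finite graded free resolutions.

\begin{lem}\label{frob}
Let $R$ be an $\Fp$-algebra and $s\in R$ a central nilpotent element with $R/s$ commutative. For every large power $q$ of $p$, raising a lift to the $q$th power defines a ring homomorphism from $R/s$ to the centre of $R$.
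\end{lem}
\begin{proof}
Since $R/s$ is commutative, $(a+s^jc)^p\equiv a^p$ modulo $s^{j+1}$ for $j\geq1$. So the map is well-defined for large $q$. Its values are central because $\mathrm{ad}(a^q)=\mathrm{ad}(a)^q$ has image in $s^qR$. Now $(a+b)^q\equiv a^q+b^q$ modulo $s$, so $(a+b)^{q^2}=(a^q+b^q)^q=a^{q^2}+b^{q^2}$. The same argument applies to products.
\end{proof}

Let $S_\sigma$ be the space of homogeneous prime ideals of $R_\sigma/t$. By Lemma \ref{frob}, a graded $R_\sigma$-module killed by a power of $t$ can be localised on $S_\sigma$. Each graded piece gives a sheaf of vector spaces, independent of $q$, with no higher cohomology.

If $\sigma'\subseteq\sigma$, then $R_{\sigma'}/t$ is a finite purely inseparable extension of the ring obtained from $R_\sigma/t$ by inverting those $t_l$ with $l$ not a type of $\sigma'$. So $S_{\sigma'}$ is an open subset of $S_\sigma$. Gluing gives a $G$-space $S$, in which $S_\sigma\cap S_{\sigma'}=S_{\sigma\cap\sigma'}$. A point of $S$ \emph{lies over} the smallest $\sigma$ for which it belongs to $S_\sigma$. The points lying over facets which contain $x$ form a closed subset $S^x$. The locus $t_l=0$ is the disjoint union of the $S^x$ with $x$ of type $l$.

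\subsection{Lattices and supports}

Let $M$ be the dual of an admissible representation of $G$, and write $M[t^\pm]=M[t_0^{\pm1},t_1^{\pm1},t_2^{\pm1}]$.

\begin{dfn}
A \emph{lattice} $L$ in $M$ is a $G^0$-equivariant collection of finitely-generated graded $R_\sigma$-submodules $L_\sigma\subseteq M[t^\pm]$ with $L_\sigma[1/t]=M[t^\pm]$. We require that, for $\sigma'\subseteq\sigma$, the module $L_{\sigma'}$ is obtained from $L_\sigma$ by inverting the $t_l$ with $l$ not a type of $\sigma'$.
\end{dfn}

Lattices exist. A chamber is a strict fundamental domain for $G^0$, so we need only consider its faces. At a vertex, use the $\m_x$-adic filtration. For a larger face $\sigma$, the intersection of the modules already chosen for its proper faces has the required localisations. So does some finitely-generated graded submodule of this intersection. Take the sum of its finitely many translates under the stabiliser of $\sigma$.

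The graded piece $L_\sigma^\n$ is an open subspace of $M$. For $\n\leq\n'$, we obtain a sheaf $L(\n,\n')$ on $S$ whose sections on $S_\sigma$ are $L_\sigma^\n/L_\sigma^{\n'}$. We abbreviate $L(N\one,N'\one)$ to $L(N,N')$. The sheaves $L(\n,\n+\e_l)$ are called \emph{layers}.

Let $\Ch(M)\subseteq S$ be the support of $L/tL$. Over a chamber, it can be computed from any finitely-generated graded $R_C$-submodule which spans $M[t^\pm]$, since any two are commensurable by a power of $t$. Taking induced and quotient lattices shows that in a short exact sequence, $\Ch$ of the middle term is the union of $\Ch$ of the outer terms. The dimension of $M$ is that of the cone $\Ch(M)\cap S_x$ in $\operatorname{Spec}\gr\Lambda_x$.

\subsection{Coordinates at a vertex}

Let $x=[\Zp^3]$, of type $0$. The facets containing $x$ correspond to flags in $\Fp^3$. Let $\xi$ be the matrix over $R_x/t_0$ whose $(i,j)$-entry is the symbol of $\exp(p^2E_{ji})-1$, placed in degree $\one$. A change of basis of $\Fp^3$ conjugates $\xi$. We write $\xi^{(p)}$ for the matrix of $p$th powers.

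Let $C\ni x$ be a chamber, and choose a basis adapted to its flag. Put $\tau_l=t_l^{(p-1)/p}$ for $l=1,2$, and $\tau_{ij}=\prod_{i\leq l<j}\tau_l$ for $i\leq j$. Define a matrix $\eta$ by
\[ \eta_{ij}=\tau_{ij}\,\xi_{ij},\qquad \eta_{ji}=\tau_{ij}^{-p}\,\xi_{ji}\qquad(i\leq j). \]
The generators $y$ of $R_C/t_0$ are the $\eta_{ji}$ for $i\leq j$ and the $\eta_{ij}^p$ for $i<j$. So the polynomial ring
\[ P_C=k[\eta,t_1^{1/p},t_2^{1/p}] \]
is finite and purely inseparable over $R_C/t_0$. It is the Rees algebra of $k[\xi]$ for two filtrations, one for each member of the flag. Hence it is independent of the adapted basis, and the $P_C$ glue over $S^x$. We describe points of $S^x$ by coordinates $(\eta,\tau_1,\tau_2)$ in an algebraically closed field, up to the action of the three-dimensional grading torus.

A \emph{coherent module} $Q$ on $S^x$ is a compatible collection of finitely-generated graded $P_C$-modules. We write $Q(\n)$ for the sheaf given by its part of degree $\n$, and $\OO$ for the collection $(P_C)$. By Lemma \ref{frob}, each $L/t_0^mL$ is a coherent module through a power of Frobenius, after rescaling the grading.

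Conjugating $\xi$ and $\xi^{(p)}$ by $\mathrm{diag}(\tau_1^p\tau_2^p,\tau_2^p,1)$ gives matrices $A$ and $B$ over $P_C$. For $i\leq j$,
\[ A_{ij}=\tau_{ij}^{p-1}\eta_{ij},\qquad A_{ji}=\eta_{ji},\qquad B_{ij}=\eta_{ij}^p,\qquad B_{ji}=\tau_{ij}^{p(p-1)}\eta_{ji}^p. \]
Let $c_1,c_2,c_3$ denote the coefficients of the characteristic polynomial. The coefficients in $z$ of $c_d(A+zB)=c_d(\xi+z\xi^{(p)})$ are global sections of sheaves $\OO(N\one)$ with $N>0$. The coefficient of $z^d$ is the $p$th power of the constant term. Let $f_1,\dots,f_6$ be the remaining coefficients.

\begin{dfn}
The \emph{nilpotent locus} $\N^x\subseteq S^x$ is defined by $f_1=\dots=f_6=0$, that is, by the nilpotence of $A+zB$. Let $\N=\bigcup_x\N^x$. We say that $M$, or its dual, has \emph{nilpotent support} if $\Ch(M)\subseteq\N$.
\end{dfn}

At a point lying over $\sigma$, the pencils $A+zB$ attached to different vertices of $\sigma$ are conjugate by monomial matrices in $z$. So $\N\cap S^x=\N^x$.

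\subsection{Infinitesimal characters}

\begin{prop}\label{casimir}
The special fibre of a family with an infinitesimal character has nilpotent support.
\end{prop}
\begin{proof}
We may replace $\T$ by a power series ring $W(k)[[w_1,\dots,w_m]]$ which surjects onto it. Fix a chamber $C$. The $(w)$-adic graded module $\gr_w(\M/p)$ is finitely-generated over $\Lambda_C[w]$, and its part of degree zero is $M=\M/\mathfrak n\M$. Choose a finitely-generated $\Z^3\times\Z$-graded $R_C[w]$-submodule $Q$ spanning $\gr_w(\M/p)[t^\pm]$, and an exact sequence
\[ F_2\to F_1\to F_0\to Q\to0 \]
with the $F_i$ graded free of finite rank. Put each $t_l=1$. The sequence lifts to an exact sequence over $\Lambda_C[[w]]$ ending in $\M/p$. As $\M$ has no $p$-torsion, it lifts further to an exact sequence over $\T[[J_C]]$ ending in $\M$. The matrix entries change only by terms of higher order in $w$ and by multiples of $p$.

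Let $q=p^r$ and $\rho=(p-1)q$. Extend each $v_x$ to a Gauss valuation on $\T[[J_x]][1/p]$, with $v_x(p)=\rho$ and $v_x(w_i)=\lceil c\rho\rceil$, where $c>0$. These are the valuations of section 4 of \cite{ST}, with commuting variables added. Complete $\T[[J_C]][1/p]$ for the three valuations, and form its Rees algebra $\widehat R$. For large $r$,
\[ \widehat R/t=(R_C/t)[w,\epsilon^{\pm1}], \]
where $\epsilon$ is the symbol of $p$. Fix $c$ small enough. Then, for all large $r$, the lifted matrices define a graded complex over $\widehat R$ whose reduction modulo $t$ is $(F_\bullet/t)[\epsilon^{\pm1}]$. This reduction is exact in the middle, because $Q$ has no $t$-torsion. Hence the cokernel $\widehat Q$ of the lifted complex has no $t$-torsion, and $\widehat Q/t=(Q/t)[\epsilon^{\pm1}]$.

Let $\Omega_d$ be the central element obtained by symmetrising $c_d$ of the matrix $(p^2E_{ji})$. In the series $p^2E_{ji}=\log(1+y)$ at the vertex $x=[\Zp^3]$, the terms of least valuation are those in $y^q$ and $y^{pq}$. They have valuation $\kappa=q-r\rho$. So $v_x(\Omega_d)=d\kappa$ for large $r$, with symbol
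\[ \epsilon^{-rd}\,c_d\big(\xi^{(q)}+\epsilon^{-1}\xi^{(pq)}\big). \]
Indeed, $\kappa/\rho\to-\infty$, so terms of lower order do not contribute. Nor does $\chi(\Omega_d)$, whose valuation divided by $\rho$ is bounded below. The same holds at the other vertices of $C$, as $\Omega_d$ is invariant under $G$.

Thus $\Omega_d-\chi(\Omega_d)$ defines an element of $\widehat R$ of degree $d\kappa\one$. It kills $\widehat Q[1/t]$ by hypothesis, and so kills $\widehat Q$. Reduce modulo $t_0$ and separate the powers of $\epsilon$. We find that each $f_i^q$ kills $Q/t_0$. Taking the part of degree zero in $w$ gives $\Ch(M)\cap S^x\cap S_C\subseteq\N^x$, and the result follows by $G$-equivariance.
\end{proof}

\section{The nilpotent locus}\label{geometry}

A point of $S^x$ is \emph{unstable} if, in some basis adapted to the facet it lies over, $\eta$ becomes strictly upper triangular after a permutation of the basis. This says that certain generators $y_{ij}$ vanish, so it does not depend on which vertex of the facet is used. The other points of $\N$ are \emph{stable}. Let $Y$ be the set of stable points, and $Y^x=Y\cap S^x$.

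\subsection{Unstable points}

\begin{prop}\label{unstable}
The set $Y$ is open in $\N$. Let $Q$ be a coherent module on $S^x$ supported on $\N^x$, and fix $\mathbf c\in\Z^3$. For all large $N$, restriction is an isomorphism
\[ H^*\big(S^x,Q(N\one+\mathbf c)\big)\cong H^*\big(Y^x,Q(N\one+\mathbf c)\big). \]
\end{prop}
\begin{proof}
We cut the unstable locus into finitely many pieces, and show that local cohomology along each piece vanishes.

There are five subspaces $V_0$ of strictly upper triangular matrices which are stable under the upper triangular group: $0$, $\langle E_{13}\rangle$, $\langle E_{12},E_{13}\rangle$, $\langle E_{13},E_{23}\rangle$ and the whole space. For a $GL_3(\Fp)$-conjugate $V$ of $V_0$, let $\overline V$ be the closure in $S^x$ of $\{\xi\in V\}$. Given $C$, the Bruhat decomposition provides an adapted basis and a permutation $w$ with $V=wV_0$, and then $\overline V\cap S_C=\{\eta\in wV_0\}$. Let $Z_d$ be the union of the $\overline V$ with $\dim V=d$, and $Z_{-1}=\emptyset$. The unstable locus is the closed set $Z_3$.

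Let $\ell(V,\sigma)$ be the least length of a permutation $w$ arising in this way from a chamber $C\supseteq\sigma$. It increases with $\sigma$. So the set $Z_d^\ell$ of points which belong to some $\overline V\subseteq Z_d$, with $\dim V=d$, and lie over a facet with $\ell(V,\sigma)\geq\ell$, is closed. If $C$ and $w$ realise the minimum, then the point belongs to
\[ \Sigma(C,w)=\{\eta\in wV_0,\ \tau_l=0\text{ whenever }s_lw<w\}\subseteq S_C, \]
where $s_1,s_2$ are the simple reflections. Otherwise an adjacent chamber would give a shorter permutation. Conversely, $\Sigma(C,w)\subseteq Z_d^{\ell(w)}$ when $w$ is the shortest permutation giving the subspace $wV_0$. The set $\Sigma(C,w)$ does not depend on the adapted basis. This is because the $l$th simple root group acts trivially on $\{\tau_l=0\}$, and preserves $wV_0$ when $s_lw>w$.

For $\nu_1,\nu_2\in\mathbb Q$, give $\tau_l$ the weight $-\nu_l$ and $\xi_{ij}$ the weight $1$. The weight is a linear function of the degree, and takes the value $1$ on $\one$. With $\nu_{ij}=\sum_{i\leq l<j}\nu_l$ for $i\leq j$, the weight of $\eta_{ij}$ is $1-\nu_{ij}$ and the weight of $\eta_{ji}$ is $1+p\nu_{ij}$. The table lists all $\Sigma(C,w)$ with $d>0$, up to reflection in the antidiagonal. In each case $\Sigma(C,w)$ is exactly the vanishing locus of the variables of positive weight.
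\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|l|l}
d&\ell&\text{entries of }wV_0&(\nu_1,\nu_2)\\ \hline
1&0&13&(\frac12,\frac12)\\
1&1&23&(-\frac1{2p},1)\\
1&2&21&(-\frac1p,\frac12)\\
1&3&31&(-\frac1{2p},-\frac1{2p})\\ \hline
2&0&12,13&(1,0)\quad *\\
2&1&21,23&(-\frac1p,1)\\
2&2&31,32&(0,-\frac1p)\quad *\\ \hline
3&0&12,23,13&(1,1)\\
3&1&21,13,23&(-\frac1p,1+\frac1p)\\
3&2&23,31,21&(-1-\frac1p,1)\\
3&3&21,32,31&(-\frac1p,-\frac1p)
\end{array}
\]
In an unstarred row, call $\Sigma(C,w)$ a \emph{piece}. In a starred row exactly one $\tau_l$ has non-zero weight, and the piece is the union of the $\Sigma(C,w)$ over the $p+1$ chambers containing the corresponding edge. For $d=0$ the only piece is $Z_0$, and we take $\nu_1=\nu_2=0$. Each piece consists of the points of some $\overline V$ lying over the facets $\sigma$ which contain a given facet and satisfy $\ell(V,\sigma)=\ell$. So it is closed outside $Z_d^{\ell+1}$.

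A point $s$ of a piece has a \emph{limit}, obtained by setting the variables of negative weight to zero. Every closed set containing $s$ contains its limit. If the limit is in $Z_{d-1}$, then so is $s$. In an unstarred row, both conditions say that an entry of weight zero vanishes. In the first starred row, both say that $\eta_{12}\prod_{c\in\Fp}(\eta_{13}-c\tau_2\eta_{12})=0$. In the second starred row, $s$ is its own limit.

A limit outside $Z_{d-1}$ belongs to only one piece of $Z_d$, since its facet and its non-zero entries determine the piece. Therefore, outside $Z_{d-1}$, a piece of length $\ell$ misses $Z_d^{\ell+1}$ and the other pieces of length $\ell$. We conclude that $Z_d^\ell\setminus(Z_d^{\ell+1}\cup Z_{d-1})$ is a finite disjoint union of relatively closed sets $\Sigma\setminus Z_{d-1}$, with $\Sigma$ a piece.

Each such set has a finite open cover whose members and their intersections have the form $\Sigma(C,w)\cap\{g\neq0\}$, with $g$ homogeneous of weight zero. Let $I\subseteq P_C$ be generated by the variables of positive weight. The weights of $H^*_I(P_C[1/g])$ are at most zero. By a finite free resolution, the weights of $H^*_I(Q[1/g])$ are bounded above. So this module vanishes in degree $N\one+\mathbf c$ for large $N$, and hence so does local cohomology along $Z_3$.
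\end{proof}

\subsection{Stable points}

\begin{lem}\label{pencil}
Let $A+zB$ be a nilpotent pencil of $3\times3$ matrices. Either $A$ and $B$ are simultaneously strictly triangular, or they have no common invariant line or plane. In the second case $\tr(A^2B^2)\neq0$, and the cubic form $u\mapsto\det(u,Au,Bu)$ is the cube of a linear form.
\end{lem}
\begin{proof}
The members of a nilpotent $2\times2$ pencil are proportional, so a reducible pair is triangular. Suppose the pair is irreducible. Then $(A+zB)^2\neq0$, since a pencil of rank one has a common kernel or image. This square is the adjugate, so it equals $v(z)\phi(z)$ for a polynomial column and row which span the two kernels. Neither has constant direction, so both have degree one. Write $v(z)=v_0+zv_1$. Then $Av_0=Bv_1=0$ and $Av_1=-Bv_0=:w$, and $v_0,w,v_1$ is a basis by irreducibility. The equations $c_1=c_2=0$ give $Aw=\alpha v_0$ and $Bw=\alpha v_1$, and $\alpha\neq0$. So $\tr(A^2B^2)=-\alpha^2$, and the cubic form is $-\alpha^2$ times the cube of the $w$-coordinate.
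\end{proof}

\begin{lem}\label{stable}
\begin{enumerate}
\item At a point of $Y^x$, either the pair $(A,B)$ is irreducible, or $A$ and $B$ have rank one and exactly one of $AB$ and $BA$ is zero.
\item At a point of $Y^x$, in any adapted basis, $\eta$ preserves no coordinate line or plane.
\item The stable points over an edge admit a quasi-finite map to $\mathbb P^1\setminus\mathbb P^1(\Fp)$.
\item There are three stable points over a chamber, called \emph{nodes}. At the node with \emph{label} $j$, the $j$th pair in \eqref{pairs} vanishes, and the four generators in the other pairs do not.
\item The sequence $f_1,\dots,f_6,t_1,t_2$ is regular in $P_C$.
\end{enumerate}
\end{lem}
\begin{proof}
We consider a stable point over each kind of facet. Rational means defined over $\Fp$.

\emph{Over the vertex}, $(A,B)=(\xi,\xi^{(p)})$. Suppose this pair is triangular. If $\xi$ is regular nilpotent, its flag is rational and the point is unstable. So $\xi=v\phi$ has rank one, $\phi v=0$, and at least one of $\phi v^{(p)}$ and $\phi^{(p)}v$ vanishes. If both vanish, then $v$ or $\phi$ has rational direction, and the point is unstable. So exactly one vanishes, say $\phi v^{(p)}$. Then $v,v^{(p)},v^{(p^2)}$ are independent and $\ker\phi=\langle v,v^{(p)}\rangle$. No rational line or plane contains $v$ or lies in $\ker\phi$, so none is preserved by $\xi$.

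\emph{Over an edge}, we may by symmetry take $\tau_1=0$ and $\tau_2=1$. Nilpotence gives
\[ A=\begin{pmatrix}0&0\\ v&m\end{pmatrix},\qquad B=\begin{pmatrix}0&u\\0&m^{(p)}\end{pmatrix}, \]
where $m$ is a nilpotent $2\times2$ matrix, and
\[ uv+\tr(mm^{(p)})=umv=um^{(p)}v=0. \]
If $m=0$, stability means that $u$ and $v$ are non-zero and have irrational directions. Then $BA=0\neq AB$. If $m\neq0$ has rational kernel, we may assume it is a multiple of $E_{23}$. Then $u=0$, or $v=0$, or $\eta_{12}=\eta_{31}=0$, and the point is unstable. If $m$ has irrational kernel $e$, then $uv\neq0$, and there are two possibilities. If $v\in e$ and $ue^{(p)}=0$, then $A$ and $B$ have rank one and $AB=0\neq BA$. If $v\in e^{(p)}$ and $ue=0$, then $A$ and $B$ are regular with different kernels, so the pair is irreducible. In all stable cases, every entry of $u$ and $v$ is non-zero, and the direction of $v$ determines the point up to finitely many choices.

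\emph{Over a chamber}, the equations say that the diagonal of $\eta$ vanishes and
\[ \sum_{i<j}\eta_{ij}^p\eta_{ji}=\eta_{13}\eta_{32}\eta_{21}=\eta_{12}\eta_{23}\eta_{31}=0. \]
If every $\eta_{ij}\eta_{ji}$ is zero, the non-zero entries form an acyclic directed graph, and the point is unstable. Otherwise two of these products are non-zero, and both entries in the third vanish. This gives three torus orbits, which satisfy the first two statements. For the labels $0,1,2$ respectively, the pair is irreducible, has $AB=0$, and has $BA=0$.

The equations over a chamber thus define a three-dimensional subset of $\mathbb A^9$. As $P_C$ admits a positive grading for which all our elements are homogeneous, the last statement follows.
\end{proof}

\subsection{Negativity}

By part 2 of Lemma \ref{stable}, the roots corresponding to non-zero entries of $\eta$ at a stable point lie in no closed half-plane. By the Hilbert--Mumford criterion, the point is stable for the grading torus and the character $\one$, in every chart containing it. So the geometric quotients glue, making $Y^x$ a scheme of finite type. Coherent modules supported on $\N^x$ give coherent sheaves on a thickening of $Y^x$. The sheaf $\OO(\n)$ is invertible for sufficiently divisible $\n$, so we may speak of the $\mathbb Q$-line bundle $\OO(\n)$ for $\n\in\mathbb Q^3$. By part 5, $Y^x$ has pure dimension two, and $t_1t_2=0$ defines a divisor on it.

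\begin{prop}\label{ample}
Each $Y^x$ is projective. The space $Y$ is a disjoint union of open and closed $G^0$-stable subsets $Y_0,Y_1,Y_2$ such that, for small rational $\varepsilon>0$, the bundle $\OO(-\one+\varepsilon\e_j)$ is ample on $Y_j\cap Y^x$ for every $x$.
\end{prop}
\begin{proof}
\emph{Properness.} It suffices to check the valuative criterion for a point $\xi$ of the dense open set lying over $x$, with values in an algebraically closed field with value group $\mathbb Q$. Given a basis of $\Fp^3$ and $\mu\in\mathbb Q^3/\mathbb Q(1,1,1)$, put
\[ \Psi(\mu)=\min_{i,j}\Big(\val\xi_{ij}+\min\big(\mu_i-\mu_j,\ p(\mu_i-\mu_j)\big)\Big). \]
If the basis is ordered so that $\mu$ decreases, this is the least valuation of an entry of $\eta$ when $\val\tau_l=\mu_l-\mu_{l+1}$. It depends only on the weighted flag defined by $\mu$. Dividing $\eta$ by such an entry and reducing gives a point $s_\mu\in\N^x$. The extensions of $\xi$ to the valuation ring in $Y^x$ come from the weighted flags with $s_\mu$ stable.

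For each of the finitely many bases, $\Psi$ is concave and piecewise linear, and it tends to $-\infty$ by Lemma \ref{stable}. So $\Psi$ attains a maximum. If $s_\mu$ is unstable, then in some adapted basis its non-zero entries correspond to roots in an open half-plane, and $\Psi$ can be increased. Thus a maximum gives an extension. If $s_\mu$ is stable, then by Lemma \ref{stable}, $\mu$ is a strict local maximum for every adapted basis. Any two weighted flags have a common adapted basis, so concavity gives uniqueness.

\emph{Decomposition.} By Lemmas \ref{pencil} and \ref{stable}, $Y^x$ is covered by three closed sets: the set $Y^x_0$ where $\det(u,Au,Bu)$ is a cube, the set $Y^x_1$ where $AB=0$, and the set $Y^x_2$ where $BA=0$. They are disjoint. Indeed, on the last two we have $A=v\phi$ and $B=v'\phi'$, with $v,v'$ independent and $\phi,\phi'$ independent, and $\phi(u)\phi'(u)\det(u,v,v')$ is not a cube.

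The nodes in $Y^x_j$ are those with label $j$. For a vertex of any type, number the three sets by the labels of their nodes. If $x'$ is adjacent to $x$, then $Y^x\cap Y^{x'}$ is a union of complete curves. Each contains a node, by part 3 of Lemma \ref{stable}. So the numberings agree, and the sets $Y_j=\bigcup_xY^x_j$ are disjoint.

\emph{Ampleness on $Y^x_1$ and $Y^x_2$.} Again let $x$ have type $0$. By symmetry we need only consider $Y^x_1$. Let $\widetilde{\mathbb P}$ be the blow-up of $\mathbb P^2$ at its rational points. Let $H$ be the class of a line, $E$ the sum of the exceptional curves, and $E'$ the sum of the strict transforms of the rational lines. Then
\[ E'=(p^2+p+1)H-(p+1)E. \]
Over the vertex, $Y_1^x$ consists of the matrices $v\phi$, where $v$ is on no rational line and $\phi$ is proportional to the cross product $v\times v^{(p)}$. We extend this parametrisation to $\widetilde{\mathbb P}$.

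Given a chamber, remove all components of $E+E'$ except the two belonging to its flag. On the remaining open set there are coordinates $a,b$, with $E=\{a=0\}$ and $E'=\{b=0\}$, such that
\[ v=(1,a,ab)^{\rm T},\qquad \phi=\big(a^pb(b^{p-1}-1),\ b(1-(ab)^{p-1}),\ a^{p-1}-1\big). \]
The functions $b^{p-1}-1$, $1-(ab)^{p-1}$ and $a^{p-1}-1$ are units there. Put
\[ \tau_1=a,\qquad \tau_2=b^{2/(p+1)},\qquad \xi=v\phi/(\tau_1\tau_2). \]
Then $\eta_{13},\eta_{23},\eta_{31},\eta_{32}$ are units, and the other entries of $\eta$ are multiples of $b^{(p-1)/(p+1)}$. This holds in every adapted basis, so we obtain stable points. The choice of roots disappears in the quotient, and we have a morphism $\widetilde{\mathbb P}\to Y^x_1$. It is surjective, as its image is closed and dense. It is injective off $E+E'$, and each component of $E+E'$ has points mapping to nodes and points not mapping to nodes. So it is finite.

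The entries of $v\phi$ generate the line bundle $(p+2)H-E$. Hence $\OO(\one)$ pulls back to
\[ (p+2)H-2E-\frac2{p+1}E'=-\frac{p(p-1)}{p+1}H. \]
The section $t_1$ shows that $\OO(-\e_1)$ pulls back to a positive multiple of $E$. So $\OO(-\one+\varepsilon\e_1)$ is ample for small $\varepsilon$.

\emph{Ampleness on $Y^x_0$.} Here $\tr(A^2B^2)$ is a nowhere vanishing section of $\OO((2p+2)\one)$. So $\OO(-\one+\varepsilon\e_0)$ is $\mathbb Q$-linearly equivalent to $\varepsilon$ times the effective divisor $\{t_1t_2=0\}$. A curve in this divisor lies in $Y_0^{x'}$ for a vertex $x'$ of type $1$ or $2$, so it has positive degree by the previous step. The complement of the divisor lies in the affine variety $\mathbb P^8\setminus\{\tr(A^2B^2)=0\}$, so every other complete curve meets the divisor. The Nakai--Moishezon criterion now applies.
\end{proof}

\section{Finite presentation}\label{fp}

\subsection{Statements}

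Write $E^j(M)=\Ext^j_{\Lambda_x}(M,\Lambda_x)$. This is again the dual of an admissible representation of $G$, and can be computed using any compact open subgroup, by section 3 of \cite{Koh}.

\begin{thm}\label{main}
Let $\pi$ be an admissible representation of $G$ with nilpotent support, and $M=\pi^\vee$. Suppose that $E^j(M)$ is finite-dimensional over $k$ for all $j\geq7$. Then $\pi$ is finitely-presented.
\end{thm}

We will deduce this from a vanishing statement.

\begin{prop}\label{vanishing}
Under these hypotheses, $M$ has a lattice $L$ with the following property. For every large $N_1$ there is $N_2\geq N_1$ such that, for each $N'\geq N_1$ and all large $N''$, the map
\[ H^i\big(S,L(N_2,N'')\big)\to H^i\big(S,L(N_1,N')\big) \]
is zero for $i=0,1$.
\end{prop}

\subsection{Overview of the proof}

\begin{itemize}
\item A lattice gives finitely-presented approximations $\pi_N$ to $\pi$. The difference between two approximations is controlled by $H^0$ and $H^1$ of the sheaves $L(N,N')$.
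\item By Proposition \ref{unstable}, these groups can be computed on $Y$, and hence separately on each $Y_j$.
\item On $Y_j$ we filter by layers in the negative direction found in Proposition \ref{ample}. The layers then have no $H^0$, and their $H^1$ comes from isolated points of depth one.
\item The hypothesis on $E^j(M)$ shows that these isolated classes disappear after a bounded number of steps.
\end{itemize}

\subsection{Proof of Theorem \ref{main}: reduction to vanishing}\label{cech}

Given a lattice, let $\GG^N_\sigma\subseteq\pi$ be the annihilator of $L_\sigma^{N\one}$. These finite-dimensional subspaces increase with $\sigma$, and exhaust $\pi$ as $N$ increases. For any such system $\GG$, form the chain complex
\[ \mathcal K_j(\GG)=\bigoplus_{C_0\cap\dots\cap C_j\neq\emptyset}\GG_{C_0\cap\dots\cap C_j}, \]
where the $C_i$ are chambers. The dual of $\mathcal K(\GG^{N'}/\GG^N)$ is the \v Cech complex of $L(N,N')$ for the cover $(S_C)$, and so computes its cohomology. The nerve of this cover is homotopy equivalent to $X$, which is contractible. So for the constant system, $\mathcal K(\pi)$ is a resolution of $\pi$.

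\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi_N=H_0\mathcal K(\GG^N)$. There are finitely many $G^0$-orbits of pairs of chambers which meet, so $\pi_N$ is a finitely-presented representation of $G^0$. We have an exact sequence
\[ H_1\mathcal K(\pi/\GG^N)\to\pi_N\to\pi\to H_0\mathcal K(\pi/\GG^N)\to0. \]
Dualising Proposition \ref{vanishing} and passing to the direct limit, the transition from $N_1$ to $N_2$ is zero on the two outer terms. It is surjective on the last term, so $\pi_N\to\pi$ is surjective for large $N$. Choose $N_1$ this large. The kernel of $\pi_{N_1}\to\pi$ maps to zero in $\pi_{N_2}$, so we obtain a section of $\pi_{N_2}\to\pi$. Thus $\pi$ is finitely-presented over $G^0$. As $G/G^0\cong\Z$, the representation $\pi$ of $G$ is the cokernel of an endomorphism of $\text{c-Ind}_{G^0}^G\pi$, and so is finitely-presented.
\end{proof}

\subsection{Proof of Theorem \ref{main}: depth}

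Keep the hypotheses of Theorem \ref{main}. Write $L^\infty=L[1/t]/L$. For $s\in Y$, let $\dim s$ be the dimension of its closure, and let $H^i_s$ denote local cohomology of the graded localisation at $s$.

\begin{lem}\label{bounded}
For any lattice $L$, there is an integer $a$ such that $t^a$ kills $H^i_s(L^\infty)$ whenever $s\in Y$ and $i+\dim s\leq1$.
\end{lem}
\begin{proof}
By equivariance we may work over one chamber. Put $R=R_C$. The ring $R/t$ is Cohen--Macaulay of dimension $11$, and $s$ has height $h=8-\dim s$. So $R[1/t]/R$ has local cohomology at $s$ only in degree $h$. Call this right module $I$. A finite free resolution of $L_C$ gives
\[ H^i_s(L^\infty)=\Tor^R_{h-i}(I,L_C), \]
and a spectral sequence converging to $\Tor^R_{j-b}(I,L_C)$ from the groups $\Ext^b_R(\Ext^j_R(L_C,R),I)$. Since $h-i\geq7$, only finitely many terms matter, all with $j\geq7$.

For such $j$, the $t$-torsion of $\Ext^j_R(L_C,R)$ is killed by a fixed power of $t$. The quotient $Q$ by this torsion embeds in $E^j(M)[t^\pm]$, so it is killed by a power of each generator $y$. For $q$ large relative to $n$, the elements $y^q$ are central in $R/t^n$, and one of them acts invertibly on $I_n=H^h_s(t^{-n}R/R)$. Hence
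\[ \Ext^*_R(Q,I_n)=\Ext^*_{R/t^n}(Q/t^n,I_n)=0. \]
As $I=\varinjlim I_n$, we get $\Ext^*_R(Q,I)=0$, and the lemma follows.
\end{proof}

\begin{lem}\label{depth}
There are a lattice $L$ and an integer $m$ with the following properties.
\begin{enumerate}
\item On $Y$, no sheaf $L(\n,\n')$ has a non-zero local section with support of dimension at most one.
\item If $s\in Y$ is a closed point at which $t_l$ vanishes, then $H^1_s(L/t_l^m)\to H^1_s(L/t_l)$ is zero.
\end{enumerate}
\end{lem}
\begin{proof}
Start with any lattice $L$, and take $a$ from Lemma \ref{bounded}. Enlarge $L_\sigma$ by adding the elements of $t^{-a}L_\sigma$ whose image in $L^\infty$ has support meeting $Y$ in dimension at most one. This is equivariant and commutes with inverting the $t_l$, so it gives a lattice. By the case $i=0$ of Lemma \ref{bounded}, the new $L^\infty$ has no non-zero local sections on $Y$ with such support. Every $L(\n,\n')$ embeds in it, which proves the first property.

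Let $s$ be closed, and put $T_s=H^1_s(L^\infty)$ for the new lattice. Since $H^0_s(L^\infty)=0$, for any monomial $u$ in the $t_l$ the group $H^1_s(L/u)$ is the $u$-torsion of $T_s$. By Lemma \ref{bounded}, $T_s=H^1_s(L/t^{a'})$ for some $a'$ independent of $s$. The module $L/t^{a'}$ is coherent and of pure dimension two on $Y$. So $T_s$ has finite graded length, and vanishes for all but finitely many $s$ in each $S_C$. Thus there is $m$ such that $t_l^{m-1}$ kills $T_s$ whenever $t_l$ vanishes at $s$. The map in the second property is multiplication by $t_l^{m-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}: conclusion}\label{path}

\begin{proof}[Proof of Proposition \ref{vanishing}]
Take $L$ and $m$ from Lemma \ref{depth}. The sheaf $L(N,N')$ is filtered by layers whose degrees lie in $\Z\one+\{0,\e_0,\e_0+\e_1\}$. By Proposition \ref{unstable}, for large $N$ its cohomology is the direct sum of its cohomology on $Y_0$, $Y_1$ and $Y_2$. So it is enough to prove the statement on each $Y_j$.

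Choose a sequence $0=\n_0\leq\n_1\leq\cdots$ in which each step adds some $\e_l$, and whose steps are periodic. Arrange that one period adds a positive multiple of $\one-\varepsilon\e_j$, with $\varepsilon<1$ as in Proposition \ref{ample}. Suppose the $r$th step adds $\e_l$. The sheaf $L(\n_r,\n_r+m\e_l)$ on $Y_j$ lives on the disjoint union of the surfaces $Y^x_j$ with $x$ of type $l$. On each surface it is one of finitely many pure two-dimensional coherent sheaves $Q$, twisted by a negative power of an ample bundle. The exponent tends to infinity with $r$.

Such a sheaf $Q$ embeds, with cokernel of finite length, in a sheaf of depth two. Sufficiently negative twists of the latter have no $H^0$ or $H^1$, by Serre duality and Serre vanishing. So for large $r$, the sheaf $L(\n_r,\n_r+m\e_l)$ has no $H^0$ on $Y^x_j$, and its $H^1$ is spanned by local cohomology at closed points. By Lemma \ref{depth},
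\[ H^i\big(Y_j,L(\n_r,\n_r+m\e_l)\big)\to H^i\big(Y_j,L(\n_r,\n_{r+1})\big) \]
is zero for $i=0,1$. Consequently, for $\n'\geq\n_r+m\one$, the map
\[ H^i\big(Y_j,L(\n_{r+1},\n')\big)\to H^i\big(Y_j,L(\n_r,\n')\big) \]
is surjective.

Given $N_1$, choose a large $r$ with $\n_r\geq N_1\one$, and then $N_2$ with $N_2\one\geq\n_r$. Given $N'$, choose $r'\geq r$ with $\n_{r'}\geq N'\one$. For large $N''$, every class in $H^i(Y_j,L(\n_r,N''\one))$ comes from $L(\n_{r'},N''\one)$, and so maps to zero in $H^i(Y_j,L(N_1,N'))$. The map in the proposition factors through this one.
\end{proof}

\subsection{Irreducible representations}

By part 5 of Lemma \ref{stable}, a module $M$ with nilpotent support has dimension at most three, that is, grade at least six. The ring $\Lambda_x$ is Auslander regular, and the biduality spectral sequence is $G$-equivariant, see \cite{Bjo} and \cite{Koh}. It has two standard consequences. First, $E^jE^6(M)$ has grade at least $j+2$ for $j\geq7$, so is finite-dimensional over $k$. Second, the natural map $M\to E^6E^6(M)$ has kernel of dimension at most two and cokernel of dimension at most one.

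\begin{cor}\label{hull}
Let $\pi$ have nilpotent support, and suppose every non-zero quotient of $\pi$ has dimension three. Then $\pi$ is finitely-generated. If $\pi$ is irreducible, it is finitely-presented.
\end{cor}
\begin{proof}
Let $M=\pi^\vee$. The module $\Ext^6_{R_C}(L_C,R_C)/t$ embeds in $\Ext^6_{R_C/t}(L_C/t,R_C/t)$, so it is supported on $\Ch(M)$. Passing from right to left modules replaces $\xi$ by $-\xi$, which preserves $\N$. So $E^6(M)$ has nilpotent support, and therefore so does $E^6E^6(M)$. By Theorem \ref{main}, the dual $\widetilde\pi$ of $E^6E^6(M)$ is finitely-presented. The hypothesis implies that $\widetilde\pi\to\pi$ is surjective. Its kernel $\pi'$ has dimension at most one.

Suppose $\pi$ is irreducible. We show that $\pi'$ is finitely-generated. Choose a finitely-generated subrepresentation $\pi''\subseteq\pi'$ whose Hilbert--Samuel multiplicity in dimension one is as large as possible. Every finitely-generated subrepresentation of $\pi'/\pi''$ is then finite-dimensional over $k$, so $SL_3(\Qp)$ acts trivially on $\pi'/\pi''$. An open subgroup of the centre acts trivially on $\pi$, hence on $\widetilde\pi$. So an open subgroup of $G$ acts trivially on $\pi'/\pi''$, which is therefore finite-dimensional by admissibility.
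\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{casimir}, $\pi$ has nilpotent support, so it has dimension at most three. If it is Cohen--Macaulay of dimension three, then $E^j(\pi^\vee)=0$ for $j\neq6$, and Theorem \ref{main} applies. If it is irreducible of dimension three, Corollary \ref{hull} applies.
\end{proof}

\section{Second homology}\label{homology}

\subsection{A criterion for infinite homology}

\begin{prop}\label{criterion}
Let $\pi$ have nilpotent support. Then $H_2(\Gamma,\pi)$ is infinite-dimensional if and only if $\Ch(\pi^\vee)\cap Y$ has dimension two.
\end{prop}
\begin{proof}
Choose any lattice, and use the notation of subsection \ref{cech}. The group $\Gamma$ acts freely on the facets of $X$, with finitely many orbits. So $\mathcal K(\pi)_\Gamma$ computes $H_*(\Gamma,\pi)$, and the terms of $\mathcal K(\GG^N)_\Gamma$ are finite-dimensional. Fix a large $N$. By Proposition \ref{unstable}, $H_2(\Gamma,\pi)$ is finite-dimensional if and only if the limit of equivariant cohomology groups
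\[ \varprojlim_{N'}H^2_\Gamma\big(Y,L(N,N')\big) \]
is. The equivariant cohomology of a layer is a finite sum of cohomology groups of coherent sheaves on the surfaces $Y^x$. So it is finite-dimensional and vanishes above degree two, and the transition maps in the limit are surjective. If $\Ch(\pi^\vee)\cap Y$ has dimension at most one, every term is zero.

Otherwise, choose $j$ such that $\Ch(\pi^\vee)\cap Y_j$ has dimension two, and take the sequence $\n_r$ of subsection \ref{path}. The $r$th layer on $Y_j$ is a negative twist of one of finitely many sheaves, so its $H^0_\Gamma$ has bounded dimension. By Riemann--Roch, its Euler characteristic is $c_rr^2+O(r)$, where $c_r\geq0$ is periodic and not always zero. So the dimension of $H^2_\Gamma(Y_j,L(\n_r,\n_{r'}))$ tends to infinity with $r'$. Since $\n_{r'}$ is cofinal with $N'\one$, and changing the starting index involves finitely many layers, the limit is infinite-dimensional.
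\end{proof}

\subsection{Injective representations}

Let $\Pi$ be as in Theorem \ref{D}. Its dual $D$ is free of finite rank over each $\Lambda_\sigma$. Consider the coefficient system
\[ \FF^N_\sigma=\bigcap_{x\in\sigma}\Pi[\m_x^N] \]
on $X$, and let $h_i(N)$ be the dimension of the $i$th cellular homology group of $\Gamma\backslash X$ with coefficients in $\FF^N$. Let $\mathfrak a_N\subseteq\T$ be the annihilator of $\Pi[\m_x^N]$, which does not depend on $x$. We need two estimates.

\begin{lem}\label{small}
Both $h_0(N)$ and $\dim_k\T/\mathfrak a_N$ are $O(N^7)$.
\end{lem}

\begin{lem}\label{euler}
We have $h_0(N)-h_1(N)+h_2(N)=cN^9+O(N^8)$, with $c>0$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{D}]
As $X$ has dimension two, $H_2$ is a left exact functor of the coefficient system. So $H_2(\Gamma\backslash X,\FF^N)$ is a $\T/\mathfrak a_N$-module whose socle embeds in $H_2(\Gamma,\Pi[\mathfrak n])$. If the latter had finite dimension $b$, then $h_2(N)\leq b\dim_k\T/\mathfrak a_N$. By Lemma \ref{small}, $h_0(N)+h_2(N)=O(N^7)$, which contradicts Lemma \ref{euler}.
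\end{proof}

\begin{proof}[Proof of Lemma \ref{small}]
Let $W_n\subseteq\m_x^nD/\m_x^{n+1}D$ be the space of classes which, for every neighbour $x'$ of $x$, have a representative in $\m_{x'}^nD$. The dual of $H_0(\Gamma\backslash X,\FF^N)$ consists of the $\Gamma$-invariant collections of elements $d_x\in D/\m_x^ND$ satisfying $d_x-d_{x'}\in\m_x^ND+\m_{x'}^ND$ on each edge. Filter this space by the least valuation $n$ of a component. Each graded piece embeds in a fixed number of copies of $W_n$. So does $\mathfrak a_n/\mathfrak a_{n+1}$, by evaluation on a basis of $D$. It therefore suffices to show that $\dim W_n=O(n^6)$.

Choose a basis of $D$ over $\Lambda_x$, and let $\sigma=\{x,x'\}$. The ring $\Lambda_x$ is free over $\Lambda_\sigma$ on finitely many monomials, compatibly with $v_x$. The resulting basis of $D$ over $\Lambda_\sigma$ defines a good $v_{x'}$-filtration, which differs from the $\m_{x'}$-adic one by a bounded shift $c$. Hence each coordinate of an element of $W_n$ is a global section of $\OO(n\one-\mathbf c)$ on $S^x$, where $\mathbf c=c\e_1+c\e_2$.

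The $f_i$ form a regular sequence, of degrees $d_i\one$ say. So
\[ h^0\big(S^x,\OO(n\one-\mathbf c)\big)\leq\sum_{j_1,\dots,j_6\geq0}h^0\Big(S^x,\big(\OO/(f_1,\dots,f_6)\big)\big((n-\textstyle\sum_ij_id_i)\one-\mathbf c\big)\Big). \]
The terms with $\sum j_id_i>n$ vanish. The others are uniformly bounded. Indeed, by Proposition \ref{unstable}, all but finitely many degrees can be computed on $Y^x$, and there $\OO(-\one)$ is nef by Proposition \ref{ample}. The sum is thus $O(n^6)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{euler}]
Let $\sigma$ be a face of a chamber $C$. The dual of $\FF^N_\sigma$ is $D/\sum_{x\in\sigma}\m_x^ND$. Up to bounded shifts, the three filtrations of $D$ are those given by a basis over $\Lambda_C$. So, up to $O(N^8)$, its dimension is the rank of $D$ times the number of monomials with $v_x<N$ for all $x\in\sigma$.

Let $a_l,b_l$ be the exponents of the $l$th pair in \eqref{pairs}, and let $u$ be the sum of the three diagonal exponents. At the vertex of type $l$, the monomial has valuation
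\[ v_l=u+\sum_i(a_i+pb_i)+(p-1)(a_l-b_l). \]
The volume of $\{\max_{x\in\sigma}v_x\leq1\}$ in the positive orthant is $\frac1{9!}\int e^{-\max v_x}$. This is proportional to the expectation of $e^{-(p-1)\max(a_l-b_l)}$, where the $a_l$ and $b_l$ are independent exponential variables of rates $1$ and $p$. The distribution function $\Phi(s)$ of $a_l-b_l$ is $e^{ps}/(p+1)$ for $s\leq0$, and $1-pe^{-s}/(p+1)$ for $s\geq0$. So if $\sigma$ has $j$ vertices, the volume is proportional to
\[ \lambda_j=(p-1)\int_{-\infty}^{\infty}e^{-(p-1)s}\Phi(s)^j\,ds=\frac{p-1}{(p+1)^j(jp-p+1)}+\sum_{i=0}^j\binom ji\Big(\frac{-p}{p+1}\Big)^i\frac{p-1}{p-1+i}. \]
This gives
\[ \lambda_1=1,\qquad \lambda_2=\frac{6p+2}{(p+1)^3},\qquad \lambda_3=\frac{33p^2+33p+6}{(p+1)^3(p+2)(2p+1)}. \]
For each vertex, $\Gamma\backslash X$ has $p^2+p+1$ edges and $(p+1)(p^2+p+1)/3$ chambers. So $c$ is a positive multiple of
\[ \lambda_1-(p^2+p+1)\lambda_2+\frac{(p+1)(p^2+p+1)}3\lambda_3=\frac{p^3(p-1)^2}{(p+1)^3(p+2)(2p+1)}.\qedhere \]
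\end{proof}

\section{Hecke eigenspaces}\label{global}

\subsection{Arithmetic families}

We use the following result of Dospinescu, Pa\v sk\=unas and Schraen. It is what is proved in the course of Theorem 1.1 of \cite{DPS}, see subsection 1.3 there. Let $\mathfrak o$ be the ring of integers of a $p$-adic field with residue field $k$.

\begin{thm}\label{dps}
Let $\M$ be a family over an $\mathfrak o$-algebra $\T$, and let $\chi$ be a homomorphism from the centre of $U(\mathfrak{gl}_3)$ to $\T^{\rm rig}$. For an irreducible algebraic representation $V$, let $\T_V$ be the quotient of $\T$ acting faithfully on $V\otimes_{\mathfrak o[[K]]}\M$. Suppose that:
\begin{itemize}
\item the quotient of $\M$ by some $\M$-regular sequence in $\mathfrak n$ is finitely-generated and projective over $\mathfrak o[[K]]$;
\item each $\T_V$ is reduced;
\item at every maximal ideal of $\T_V[1/p]$, the map $\chi$ specialises to the infinitesimal character of $V$.
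\end{itemize}
Then $\M$ has an infinitesimal character.
\end{thm}

This applies to the completed homology $\M$ of our unitary group, localised at a maximal ideal $\mathfrak n$ of the Hecke algebra. Indeed, $\M$ is projective over $\mathfrak o[[K]]$, and the Hecke operators act semisimply on classical forms. The map $\chi$ is given by the Sen polynomial of the Galois pseudocharacter with values in $\T$, which exists by Theorem 1.1 of \cite{PQ}. The third condition is then the known description of the Hodge--Tate weights at classical points. See section 9.9 of \cite{DPS}, and \cite{PQ} for the removal of the assumption of residual irreducibility.

So every Hecke eigenspace is the special fibre of a family with an infinitesimal character. It also has the form $\Pi[\mathfrak n]$, with $\Pi=(k\otimes_{\mathfrak o}\M)^\vee$ as in Theorem \ref{D}.

\subsection{Supersingular subquotients}

\begin{lem}\label{finite}
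Let $\pi$ be a smooth representation of $G$ over a field of characteristic $p$, on which the central element $p$ acts with finite order. If $\pi$ is of type $FP_2$, then $H_2(\Gamma,\pi)$ is finite-dimensional.
\end{lem}
\begin{proof}
The subgroup $\Gamma\times p^\Z$ is discrete, torsion-free and cocompact in $G$. So the compact induction of a finite-dimensional representation is free of finite rank over its group algebra. Hence $H_2(\Gamma,\pi)$ is finitely-generated over the Noetherian group algebra of $p^\Z$, and $p^\Z$ acts through a finite quotient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The first part follows from Theorem \ref{C}. For the second, call a subquotient $\pi'$ of $\pi$ \emph{large} if $\Ch(\pi'^\vee)\cap Y$ has dimension two. The support of a large representation contains a component of some $Y^x$. So a large representation has dimension three, and its support contains a stable point lying over a vertex.

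By Theorem \ref{D} and Proposition \ref{criterion}, $\pi$ is large. Admissible representations are Artinian, so $\pi$ has a minimal large subrepresentation $\pi_1$. Every non-zero quotient of $\pi_1$ is large. By Corollary \ref{hull}, $\pi_1$ is finitely-generated, so it has an irreducible quotient $\pi_0$, which is large. After extending $k$ and passing to a direct summand, we may assume that $\pi_0$ is absolutely irreducible. By Proposition \ref{criterion}, $H_2(\Gamma,\pi_0)$ is infinite-dimensional. By Lemma \ref{finite}, $\pi_0$ is not of type $FP_2$.

Suppose that $\pi_0$ is not supersingular. By Herzig's classification \cite{Her}, after extending $k$ it is a subquotient of the parabolic induction of an admissible representation of a proper Levi subgroup. Restricted to $J_x$, this induction is a finite sum of representations induced from groups $J_x\cap P$, where $P$ is a proper parabolic subgroup whose unipotent radical acts trivially. The symbols of elements of this radical vanish on the support of the corresponding summand. So every matrix $\xi$ in the support preserves a rational line or plane. By part 2 of Lemma \ref{stable}, no such point is stable, a contradiction.
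\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The representation $\pi_0$ above is finitely-presented, and $H_2(\Gamma,\pi_0)$ is infinite-dimensional. Both properties persist when we regard $\pi_0$ as a representation over $\Fp$ and extend scalars to the given field. By Lemma \ref{finite}, the map of compact inductions in a finite presentation has a kernel which is not finitely-generated. So the finitely-presented smooth representations are not closed under kernels. By subsection 7.7 of \cite{Tim}, they do not form an abelian category.
\end{proof}

The source and target of this map are also finitely-presented as smooth $\mathfrak o$-linear representations. So Conjecture 6.1.4 of \cite{EGH} fails for $GL_3(\Qp)$, for every $p$.

\subsection{Patched representations}

Let $p\geq5$. Given $\bar\rho:\mathrm{Gal}(\overline{\mathbb Q}_p/\Qp)\to GL_3(k)$, let $M_\infty$ be a patched module over $R_\infty$ as constructed in \cite{CEG}. Its special fibre $\pi(\bar\rho)$ is the candidate for the representation attached to $\bar\rho$ by a mod $p$ local Langlands correspondence.

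\begin{cor}
Both conclusions of Theorem \ref{B} hold for $\pi(\bar\rho)$. If $R_\infty$ is formally smooth over $\mathfrak o$, then $\pi(\bar\rho)$ is itself finitely-presented.
\end{cor}
\begin{proof}
The hypotheses of Theorem \ref{dps} are verified for $M_\infty$ in \cite{DPS}. The module $M_\infty$ is finitely-generated and projective over $S_\infty[[K]]$, where $S_\infty$ is a power series ring over $\mathfrak o$ with $\dim R_\infty=\dim S_\infty+6$. So Theorem \ref{D} applies to $(k\otimes_{S_\infty}M_\infty)^\vee$, and the proof of Theorem \ref{B} goes through unchanged.

By Theorem \ref{C}, $\pi(\bar\rho)$ has dimension at most three. If $R_\infty$ is formally smooth, then by the miracle flatness theorem in Appendix A of \cite{GN}, a regular system of parameters of $R_\infty$ is regular on the Cohen--Macaulay module $M_\infty$. So $\pi(\bar\rho)$ is Cohen--Macaulay of dimension three, and Theorem \ref{C} applies.
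\end{proof}

\end{document}
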